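\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prg}{}[section]
\numberwithin{equation}{section}

\newcommand{\Zz}{\mathbb Z}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Cc}{\mathbb C}
\newcommand{\OQq}{\overline{\mathbb Q}}
\newcommand{\EE}{\mathcal E}
\newcommand{\JJ}{\mathcal J}
\newcommand{\KK}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\XX}{\mathcal X}
\newcommand{\av}{{\bf a}}
\newcommand{\x}{{\bf x}}
\newcommand{\y}{{\bf y}}
\newcommand{\g}{{\bf g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Zeros of power sums of bounded rank]
{A quasi-polynomial bound for the number of zeros of a power sum of bounded rank}
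\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11B37, 11D61, 11J87}
\keywords{Linear recurrence sequences, zero multiplicity, sparse polynomials}

\begin{document}

\begin{abstract}
Let $\alpha_1,\ldots,\alpha_n$ be non-zero complex numbers, no quotient of two of
which is a root of unity. The known uniform bounds for the number of integers $z$
with $a_1\alpha_1^z+\cdots+a_n\alpha_n^z=0$ grow at least exponentially with $n$.
We prove the bound $\exp(cr^3(\log n)^2)$, where $r$ is the rank of the
multiplicative group generated by the quotients $\alpha_i/\alpha_j$.
Thus, in a torus of fixed dimension, a hypersurface defined by $n$ monomials meets
a Zariski dense cyclic subgroup in at most $n^{O(\log n)}$ points, whatever its
degree and field of definition.

We also show, with no assumption on the rank, that the distances from the
solutions to any given integer lie in at most $n^c$ dyadic intervals.
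\end{abstract}

\maketitle

\section{Introduction}\label{s1}

\begin{prg}
Let $n\geq 2$, let $\alpha_1,\ldots,\alpha_n\in\Cc^*$, and let
$a_1,\ldots,a_n\in\Cc$ be not all zero. We consider the equation
\begin{equation}\label{1.1}
a_1\alpha_1^z+\cdots+a_n\alpha_n^z=0\quad\text{in } z\in\Zz
\end{equation}
under the assumption that
\begin{equation}\label{1.2}
\alpha_i/\alpha_j\ \text{is not a root of unity for } i\neq j.
\end{equation}
Its solutions are the zeros of a simple, non-degenerate linear recurrence sequence
of order at most $n$. By the Skolem--Mahler--Lech Theorem they are finite in number,
and it is an old problem to determine how this number can grow with $n$.

For algebraic data, van der Poorten and Schlickewei \cite{vdPS} gave a bound which
is linear in $n$, but depends on the degree of the field and on the number of prime
ideals occurring in the $\alpha_i$. Schlickewei \cite{Schl} removed the dependence
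on the primes. Evertse, Schlickewei and Schmidt \cite{ESS} obtained the bound
$\exp((6n)^{3n})$, which involves $n$ alone, and Amoroso and Viada \cite{AV1}
reduced this to $\exp(n^{O(1)})$. For recurrences with multiple roots see
\cite{Schm99}, \cite{AV2}. In the other direction, the examples of Bavencoffe and
B\'ezivin \cite{BB} have about $n^2/2$ zeros.
\end{prg}

\begin{prg}
In many instances of \eqref{1.1} the $\alpha_i$ are monomials in a few numbers
$\gamma_1,\ldots,\gamma_r$. The equation then reads
\begin{equation}\label{1.3}
F(\gamma_1^z,\ldots,\gamma_r^z)=0,
\end{equation}
where $F$ is a Laurent polynomial with $n$ terms. For fixed $r$, the results of
R\'emond \cite{Rem} and of \cite{AV1} on subvarieties of tori give bounds which are
polynomial in the degree of $F$. Descartes' rule of signs, and Lenstra's theorem
\cite{Len} on the roots of lacunary polynomials in a number field, suggest that
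the number of terms should be able to take the place of the degree. But to our
knowledge, already for $r=2$ the only bounds independent of the degree and of the
field are the general ones above. Our main result replaces their exponential growth
by quasi-polynomial growth.

\begin{thm}\label{th1}
Assume \eqref{1.2}, and suppose that the quotients $\alpha_i/\alpha_j$ generate a
group of rank at most $r$. Then \eqref{1.1} has at most
\[
\exp\big(c\,r^3(\log n)^2\big)
\]
solutions, where $c$ is an effectively computable absolute constant.
\end{thm}

\begin{cor}\label{cor}
Let $\gamma_1,\ldots,\gamma_r\in\Cc^*$ be multiplicatively independent, and let
$F\in\Cc[X_1^{\pm1},\ldots,X_r^{\pm1}]$ be non-zero with at most $n$ terms.
Then \eqref{1.3} has at most $n^{cr^3\log n}$ solutions $z\in\Zz$.
\end{cor}

One ingredient of the proof is an interval result, in which the rank plays no role.

\begin{thm}\label{th2}
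Assume \eqref{1.2}, and let $z_0\in\Zz$. There are at most $n^{c'}$ integers $k$ for
which \eqref{1.1} has a solution with $2^k\leq|z-z_0|<2^{k+1}$. Here $c'$ is an
effectively computable absolute constant.
\end{thm}

Equation \eqref{1.1} can have $n-1$ solutions when $r=1$. So for fixed $r$, the
logarithm of our bound is within a factor $O(\log n)$ of the truth. We have not been
able to remove this factor and reach a polynomial bound. Further, Theorem \ref{th1}
is subexponential in $n$ only for $r=o(n^{1/3}(\log n)^{-2/3})$, and we do not treat
recurrences with multiple roots.
\end{prg}

\begin{prg}
We sketch the proofs. That of Theorem \ref{th2} uses the method by which Schmidt
\cite{Schm72} proved his Subspace Theorem, in the absolute form due to Evertse and
Schlickewei \cite{ES}. From Evertse and Ferretti \cite{EF} we take the use of
Hoeffding's inequality, which allows the exponents at an auxiliary place to vary
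from one solution to the next. Their construction of the auxiliary polynomial goes
back to Faltings and W\"ustholz \cite{FW}. We cannot apply the interval result of
\cite{EF} itself, since it contains a factor $2^{2n}$ caused by the passage to an
exterior power. (A version for sets of weights is given in \cite{St}.) We work
instead with polynomials in several vector variables, and make them vanish to high
order along a determinantal divisor. Filtrations by the order along a divisor are
familiar from \cite{FW}, \cite{CZ}, \cite{RV}. The idea of splitting a power sum
according to the heights of the $\alpha_i/\alpha_j$ is in \cite{SSW}.

For Theorem \ref{th1} we consider the space of all equations \eqref{1.1} that hold on
a given set of integers. By Theorem \ref{th2}, a set of solutions contains two large
blocks which are short compared with their distance. Two gap principles show that
new equations hold on one of the blocks. If each such step gave only one new
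equation, we would need $n$ steps and end with an exponential bound. The point is to
gain at all scales of the heights of the $\alpha_i$ at once. In $2r$ steps this
multiplies the number of independent equations by a constant factor, unless a
definite proportion of the $\alpha_i$ can be discarded.
\end{prg}

\begin{prg}
In Section \ref{s2} we state this reduction and deduce Theorem \ref{th1} from it.
Sections \ref{s3} and \ref{s4} contain lemmas on heights. Theorem \ref{th2} is proved
in Sections \ref{s5}--\ref{s7}, and the reduction in Sections \ref{s8} and \ref{s9}.
\end{prg}

\section{Deduction of Theorem \ref{th1} from a reduction step}\label{s2}

Throughout, $c_1,c_2,\ldots$ are effectively computable absolute positive integers,
and the constants implied by $O$ and $\ll$ are absolute and effective.

It suffices to prove Theorems \ref{th1} and \ref{th2} for algebraic $\alpha_i,a_i$.
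Indeed, let $\mathcal O$ be the $\Qq$-algebra generated by the $a_i$ and
$\alpha_i^{\pm1}$. By Noether normalization there is $d$ such that every non-zero
element of $\mathcal O$ has non-zero image under some homomorphism from $\mathcal O$
to a number field of degree at most $d$. Let $M$ be a common multiple of the orders of
the roots of unity of degree at most $d$. Apply this to
$a_l\prod_{i<j}(\alpha_i^M-\alpha_j^M)$, where $a_l\neq0$. The resulting
specialization preserves \eqref{1.2} and all solutions of \eqref{1.1}, and does not
increase the rank.

A finite set $A\subset\OQq^*$ is called \emph{non-degenerate} if no quotient of two
distinct elements is a root of unity. Its \emph{rank} is that of the group generated
by these quotients. Let $K$ be a number field containing $A$. For $B\subseteq A$ and
$Y\subseteq\Zz$, put
\[
\EE(B,Y):=\Big\{\av\in K^B:\ \sum_{\alpha\in B}a_\alpha\alpha^z=0
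\text{ for all } z\in Y\Big\},\qquad e(B,Y):=\dim\EE(B,Y).
\]
We view $K^B$ as a subspace of $K^A$. The numbers $e(B,Y)$ do not change if $A$ is
multiplied by a constant or $Y$ is translated.

\begin{prop}\label{main}
Let $A$ be non-degenerate of rank at most $r$, with $|A|\leq n$. Let $Y\subset\Zz$ be
finite, with $e(A,Y)>0$ and $|Y|\geq n^{c_4r^2}$. Then there are non-empty sets
$A_1\subseteq A$, $Y_1\subseteq Y$ with
\[
|Y_1|\geq n^{-c_4r^2}|Y|,\qquad
\frac{e(A_1,Y_1)}{|A_1|^{16r}}\geq\frac{17}{16}\cdot\frac{e(A,Y)}{|A|^{16r}}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $A=\{\alpha_1,\ldots,\alpha_n\}$ and let $Y$ be a finite set of solutions.
The quotient $e(A,Y)/|A|^{16r}$ is at least $n^{-16r}$, and no such quotient
exceeds $1$. So Proposition \ref{main} can be applied at most $O(r\log n)$ times in
succession. Hence $\log|Y|\ll r^3(\log n)^2$.
\end{proof}

\section{Lemmas on heights}\label{s3}

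Let $M_K$ be the set of places of $K$. For $v\in M_K$ above the place $p$ of $\Qq$,
let $\|\cdot\|_v$ be the absolute value extending $|\cdot|_p^{[K_v:\Qq_p]/[K:\Qq]}$.
Put $\delta_v:=[K_v:\Rr]/[K:\Qq]$ if $v$ is infinite and $\delta_v:=0$ otherwise.
The height of a non-zero vector is $h(\x):=\sum_v\log\max_i\|x_i\|_v$, and that of a
number is $h(\alpha):=h((1,\alpha))$. Thus
$\sum_v\big|\log\|\alpha\|_v\big|=2h(\alpha)$ for $\alpha\in K^*$. On a non-degenerate
set $A$, the function $h(\alpha/\beta)$ is a metric. We denote the diameter of $A$
by $\diam A$. For $Y\subset\Zz$, $\diam Y$ has its usual meaning. Put
\[
\Lambda(\kappa):=4n\kappa+\log (2n)!+\log 2n .
\]

\begin{lemma}\label{cramer}
Let $\XX$ be the kernel of a matrix with at most $2n$ columns. Suppose that for each
column there are $\alpha\in K^*$ and $E\geq0$ with $Eh(\alpha)\leq\kappa$, such that
every entry of the column is $0$ or $\alpha^j$ with $|j|\leq E$.

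(i) $\XX$ has a basis of vectors of height at most $\Lambda(\kappa)$.

(ii) Suppose that the coordinates $x_i$ $(i\in I)$ form a basis of the linear forms
on $\XX$. Then there are $C_v\geq1$ with $\sum_v\log C_v\leq\Lambda(\kappa)$ and
\[
\max_j\|x_j\|_v\leq C_v\max_{i\in I}\|x_i\|_v\quad\text{for }\x\in\XX,\ v\in M_K.
\]
\end{lemma}

\begin{proof}
The vector consisting of $1$ and all minors of the matrix has height at most
$2n\cdot2\kappa+\log(2n)!$. By Cramer's rule, on $\XX$ every coordinate is a linear
combination of the $x_i$ $(i\in I)$ whose coefficients are, up to sign, entries of
this vector divided by one fixed non-zero entry. Both assertions follow from the
product formula.
\end{proof}

The rank enters our argument only through the next lemma.

\begin{lemma}\label{order}
Let $A$ be non-degenerate of rank at most $r$, with $1\in A$ and $2\leq|A|\leq n$.
There are sets $S_1,\ldots,S_r\subseteq M_K$ and linear orderings
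$\prec_1,\ldots,\prec_r$ of $A$ with the following properties.

(i) If $\alpha\prec_j\beta$ and $v\in S_j$, then $\|\alpha\|_v\leq\|\beta\|_v$.

(ii) With $\varphi_j(\alpha):=\sum_{v\in S_j}\log\|\alpha\|_v$ we have
\[
\max_{1\leq j\leq r}|\varphi_j(\alpha)-\varphi_j(\beta)|\geq n^{-3r}h(\alpha/\beta)
\quad\text{for }\alpha,\beta\in A.
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the group generated by $A$. The functions $\log\|\cdot\|_v$ lie in the
space $\operatorname{Hom}(\Gamma,\Rr)$ of dimension at most $r$, and almost all of
them are zero. The hyperplanes $\{\varphi:\varphi(\alpha)=\varphi(\beta)\}$
($\alpha\neq\beta\in A$) divide this space into at most $n^{2r}$ open chambers, each
of which orders $A$. Assign each $v$ to a chamber whose closure contains
$\log\|\cdot\|_v$. For a chamber $C$, let $\varphi_C$ be the sum of the functions
assigned to $C$. Then $\sum_C|\varphi_C(\alpha/\beta)|=2h(\alpha/\beta)$.

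Among the $\varphi_C$, choose a basis of their span whose determinant has maximal
absolute value. Repeating members if necessary, call it $\varphi_1,\ldots,\varphi_r$.
Every $\varphi_C$ is a combination of these with coefficients in $[-1,1]$. Hence
$2h(\alpha/\beta)\leq rn^{2r}\max_j|\varphi_j(\alpha/\beta)|$, which gives (ii).
\end{proof}

\section{Solutions of small height}\label{s4}

We need a weak quantitative form of the equidistribution of the conjugates of a number
of small height; compare \cite{Mig}, \cite{Bilu}. Let $\sigma$ be a uniformly
distributed random embedding of $K$ in $\Cc$. For $x\in K^*$, put
$u(x):=\sigma(x)/|\sigma(x)|$.

\begin{lemma}\label{equi}
If $x\in K^*$ is not a root of unity and $h(x)\leq\eps\leq1/4$, then
$|\mathbb E\,u(x)|\ll\eps^{1/8}$.
\end{lemma}

\begin{proof}
Let $x_1,\ldots,x_d$ be the conjugates of $x$. Dobrowolski's theorem \cite{Dob} implies
$h(x)\gg d^{-3}$, so $d\gg\eps^{-1/3}$. Put $u_i:=x_i/|x_i|$ and
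$t_i:=\big|\log|x_i|\big|$. Then $\sum_it_i\leq2d\eps$, and
\[
|x_i-x_j|\leq\max(1,|x_i|)\max(1,|x_j|)\,(|u_i-u_j|+t_i+t_j).
\]
Put $\varrho:=1-\sqrt\eps$. We have
$|1-\varrho u_i\bar u_j|^2=\eps+\varrho|u_i-u_j|^2$ and
\[
\sum_{i,j}\log|1-\varrho u_i\bar u_j|
=-\sum_{k\geq1}\frac{\varrho^k}{k}\Big|\sum_iu_i^k\Big|^2
\leq-\varrho d^2|\mathbb E\,u(x)|^2.
\]
The discriminant of the minimal polynomial of $x$ over $\Zz$ is a non-zero integer.
Therefore
\begin{align*}
-2\eps&\leq d^{-2}\sum_{i\neq j}\log(|u_i-u_j|+t_i+t_j)\\
&\leq-\varrho|\mathbb E\,u(x)|^2+\frac{\log(1/\eps)}{2d}+(\varrho^{-1/2}-1)+4\sqrt\eps,
\end{align*}
and so $|\mathbb E\,u(x)|^2\ll\eps^{1/4}$.
\end{proof}

\begin{prop}\label{small}
Let $A$ be non-degenerate with $|A|\leq n$, and let $Y\subset\Zz$ be finite with
$|Y|\geq16n^2$ and $e(A,Y)>0$. Then $\diam A\cdot\diam Y\geq n^{-c_1}$.
\end{prop}

\begin{proof}
We may assume that $|Y|=M:=16n^2$, $1\in A$ and $0\in Y$. Suppose that
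$\diam A\cdot\diam Y<\eps:=n^{-c_1}$, with $c_1$ large. Consider the random matrix
$U:=(u(\alpha^z))_{z\in Y,\alpha\in A}$. The matrix $U^*U-MI$ has zero diagonal. For
$\alpha\neq\beta$, Lemma \ref{equi} gives
\[
\mathbb E\Big|\sum_{z\in Y}u\big((\beta/\alpha)^z\big)\Big|^2
=\sum_{z,z'\in Y}\mathbb E\,u\big((\beta/\alpha)^{z-z'}\big)\leq M+O(M^2\eps^{1/8}).
\]
So the Hilbert--Schmidt norm satisfies $\mathbb E\|U^*U-MI\|^2\leq M^2/12$. With
probability at least $2/3$ this norm is at most $M/2$, and then all singular values
of $U$ are at least $\sqrt{M/2}>1$.

Again with probability at least $2/3$, we have
$\sum_{z,\alpha}\big|\log|\sigma(\alpha^z)|\big|\leq6nM\eps\leq1/2$, and then the matrix
$(\sigma(\alpha^z))$ differs from $U$ by a matrix of norm at most $1$. Hence for
some $\sigma$ its columns are linearly independent. This contradicts $e(A,Y)>0$.
\end{proof}

\section{Large solutions and twisted heights}\label{s5}

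Put $m:=n^{c_2}$ and $\Omega:=e^{m^2}$, where $c_2$ is sufficiently large.
Theorem \ref{th2} will be deduced from the following result. It is important that the
coefficient vector may vary with the solution.

\begin{prop}\label{roth}
Let $A$ be non-degenerate with $2\leq|A|\leq n$, and put $H:=\diam A$. Let
$A=A'\cup A''$ be a partition with $h(\alpha/\beta)\geq H/n$ for $\alpha\in A'$,
$\beta\in A''$. Then there are no positive integers $z_1,\ldots,z_m$ with
$z_{\nu+1}\geq\Omega z_\nu$ $(\nu<m)$ such that for each $z\in\{z_1,\ldots,z_m\}$ there
is $\av\in K^A$ with
\begin{equation}\label{5.1}
\sum_{\alpha\in A}a_\alpha\alpha^z=0,\qquad\sum_{\alpha\in A'}a_\alpha\alpha^z\neq0,
\qquad zH\geq\Omega(1+h(\av)).
\end{equation}
\end{prop}

If $|A|=2$, the first condition in \eqref{5.1} gives $h(\av)=zH$, against the third.
So we assume that $N:=|A|-1\geq2$. In the rest of this section we study one pair
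$z,\av$ with \eqref{5.1}.

Let $V:=\{\x\in\OQq^A:\sum_\alpha x_\alpha=0\}$. Any $N$ of the $x_\alpha$ are
coordinates on $V$. For $v\in M_K$, let $I_v$ be obtained from $A$ by removing an
element with maximal $\|\alpha\|_v$. For all $v$ at which the elements of $A$ have
absolute value $1$ we remove the same element, and we call the remaining coordinates
$X_1,\ldots,X_N$. Fix a finite place $v_0$ of this kind. Put
\[
c_{\alpha v}:=\log\|\alpha\|_v-\frac1N\sum_{\beta\in I_v}\log\|\beta\|_v
\quad(\alpha\in I_v),\qquad H':=h((\alpha)_{\alpha\in A}).
\]
Then
\begin{equation}\label{5.2}
H\leq H'\leq nH,\qquad\sum_{\alpha\in I_v}c_{\alpha v}=0,\qquad
\sum_v\max_{\alpha\in I_v}|c_{\alpha v}|\leq2nH.
\end{equation}
For a place $w$ above $v$ of a finite extension $E$ of $K$, put
$d(w|v):=[E_w:K_v]/[E:K]$, $I_w:=I_v$ and $c_{\alpha w}:=d(w|v)c_{\alpha v}$. The
twisted height of $\x\in V\cap E^A$ is
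\[
H_z(\x):=\prod_{w\in M_E}\max_{\alpha\in I_w}\|x_\alpha\|_we^{-zc_{\alpha w}}.
\]
Let $\lambda_i$ be the infimum of all $\lambda$ such that $V$ contains $i$ linearly
independent points with $H_z\leq\lambda$.

We use the absolute versions of Minkowski's Theorem, due to Roy and Thunder \cite{RT},
and of Davenport's Lemma. See \cite[Corollary 7.2, Lemma 9.2]{ES}; we state them in the
form of \cite[Proposition 9.2, Lemma 11.3]{EF}. To match the normalization there, take
the parameter $e^{2nHz}$ and the exponents $c_{\alpha v}/2nH$.

\begin{lemma}\label{dav}
We have $N^{-N/2}\leq\lambda_1\cdots\lambda_N\leq2^{N(N-1)/2}$. There are a finite
extension $E$ of $K$, a basis $\g_1,\ldots,\g_N\in E^A$ of $V$ and a permutation $\pi$
of $\{1,\ldots,N\}$ such that for all $i,j$ and $w\in M_E$,
\begin{align*}
\|x_\alpha(\g_j)\|_w&\leq e^{zc_{\alpha w}}&&(w\nmid v_0,\ \alpha\in I_w),\\
\|X_{\pi(i)}(\g_j)\|_w&\leq\big(3^{N^2}\min(\lambda_i,\lambda_j)\big)^{d(w|v_0)}
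&&(w\mid v_0).
\end{align*}
\end{lemma}

\begin{lemma}\label{gap}
Put $\eta:=1/(4n^3)$. We have $|\log\lambda_i|\leq2nzH$ for all $i$, and there is
$k\in\{1,\ldots,N-1\}$ with the following properties.

(i) $\lambda_k/\lambda_{k+1}\leq e^{-\eta zH}$.

(ii) The span $T$ of $\g_1,\ldots,\g_k$ is given by equations
$x_\beta=\sum_{\alpha\in I}\xi_{\beta\alpha}x_\alpha$ $(\beta\in A\setminus I)$, where
$|I|=k$, and one of the $\xi_{\beta\alpha}$ has height at least $zH/2n$.
\end{lemma}

\begin{proof}
For non-zero $\x\in V$ put $\x^*:=(\alpha^{-z}x_\alpha)_{\alpha\in A}$. By the product
formula, $\sum_v\sum_{\beta\in I_v}\log\|\beta\|_v=-H'$. The coordinate omitted from
$I_v$ is minus the sum of the others, and belongs to a maximal $\|\alpha\|_v$. Hence
\begin{equation}\label{5.3}
h(\x^*)-\log n\leq\log H_z(\x)+zH'/N\leq h(\x^*).
\end{equation}
Put $\mu_i:=\log\lambda_i+zH'/N$. The point $\x_0:=(a_\alpha\alpha^z)$ lies in $V$, so
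\[
-\log n\leq\mu_1\leq h(\av),\qquad\mu_1+\cdots+\mu_N=zH'+O(n^2).
\]
Since $zH\geq\Omega(1+h(\av))$, this gives the bound for $|\log\lambda_i|$. It also
shows that $\mu_{k+1}-\mu_k\geq\eta zH$ for some $k$. Take the least such $k$. Then (i)
holds, and $\mu_1+\cdots+\mu_k\leq nh(\av)+zH/4n$.

We have $H_z(\g_j)\leq3^{N^2}\lambda_j$. So by \eqref{5.3},
\begin{equation}\label{5.4}
h(\g_1^*\wedge\cdots\wedge\g_k^*)\leq nh(\av)+zH/4n+O(n^3)\leq zH/2n.
\end{equation}
The points $\x_0,\g_1,\ldots,\g_k$ all have twisted height below $\lambda_{k+1}$.
Hence $\x_0\in T$.

Choose $I$ such that the $x_\alpha$ $(\alpha\in I)$ are coordinates on $T$. Suppose that
$\xi_{\beta\alpha}=0$ whenever $\alpha,\beta$ lie in different parts of the partition.
Then $T$ is stable under the projection onto $\OQq^{A'}$. So the projection of $\x_0$
lies in $V$, contrary to \eqref{5.1}. Thus some $\xi_{\beta\alpha}\neq0$ has
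$h(\alpha/\beta)\geq H/n$. Up to sign, $\xi_{\beta\alpha}(\alpha/\beta)^z$ is a quotient
of two coordinates of the vector in \eqref{5.4}. Therefore
$h(\xi_{\beta\alpha})\geq zH/n-zH/2n$.
\end{proof}

\section{An auxiliary polynomial vanishing along determinants}\label{s6}

Suppose that $z_1,\ldots,z_m$ as in Proposition \ref{roth} exist. The objects attached
to $z_\nu$ in Section \ref{s5} receive an index $\nu$. Put
\[
Z:=4n^2z_1\cdots z_m,\quad t_\nu:=Z/z_\nu,\quad p_\nu:=N-k_\nu,\quad
\theta:=\frac1{16n^2},\quad\eps:=\frac1{10^3n^7}.
\]
Then $t_1+\cdots+t_m\leq2t_1$ and $ZH\geq\Omega t_1$.

The $\nu$-th \emph{block of variables} consists of $p_\nu$ vectors
$\y_{\nu1},\ldots,\y_{\nu p_\nu}$ ranging over $V$. Once coordinates on $V$ are chosen,
it is a $p_\nu\times N$ matrix of variables. Let $\PP_\nu$ be the space of polynomials in
this block which are homogeneous of degree $t_\nu$ in each vector, and put
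$\PP:=\PP_1\otimes\cdots\otimes\PP_m$. Then $\dim\PP\leq n^{2nt_1}$.

Let $\Delta=(\Delta_1,\ldots,\Delta_m)$, where $\Delta_\nu$ is a non-zero multilinear
function of the $\nu$-th block. For $\tau>0$, let $\JJ(\Delta,\tau)$ be the span of the
polynomials in $\PP$ divisible by a product $\prod_\nu\Delta_\nu^{f_\nu}$ with
$\sum_\nu f_\nu/t_\nu\geq\tau$.

We use Hoeffding's inequality \cite{Hoe}: if $m$ independent random variables each take
their values in an interval of length $b$, then their sum exceeds its mean by $sm$ or
more with probability at most $\exp(-2ms^2/b^2)$.

\begin{lemma}\label{det}
Suppose that each $\Delta_\nu$ is a $p_\nu\times p_\nu$ minor of the $\nu$-th matrix of
variables.

(i) The polynomials in $\PP$ with integer coefficients have a $\Zz$-basis of
polynomials $M\prod_\nu\Delta_\nu^{f_\nu}$, with $M$ a monomial. Those with
$\sum_\nu f_\nu/t_\nu\geq\tau$ form a basis of $\JJ(\Delta,\tau)$.

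(ii) $\JJ(\Delta,\tau)$ is the common kernel of linear forms in the coefficients, whose
own coefficients are integers of absolute value at most $n^{2t_1}$.

(iii) $\JJ(\Delta,\theta m)$ has codimension at most $e^{-2\theta^2m}\dim\PP$.
\end{lemma}

\begin{proof}
(i) Choose a monomial order for which the leading term of each $\Delta_\nu$ is the product
of its diagonal entries. Let $M$ run through the monomials divisible by none of these
products. The leading monomials of the resulting elements of $\PP$ run exactly once
through all monomials of $\PP$, which gives the first assertion. The second follows by
applying the first in lower degrees.

(ii) In the square matrix with determinant $\Delta_\nu$, replace the first row by a linear
combination of the other rows with new variables as coefficients, plus
$(W_\nu,0,\ldots,0)$. Call this substitution $\psi$. Then $\psi(\Delta_\nu)$ is $W_\nu$
times a non-zero polynomial free of $W_\nu$. For $W_\nu=0$ we get a dense subset of the
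irreducible hypersurface $\Delta_\nu=0$. So on $\PP_\nu$, the order of $\psi(G)$ in
$W_\nu$ equals the order of $G$ along $\Delta_\nu$. Hence the lowest terms in $W_\nu$ of
the images of the basis of $\PP_\nu$ from (i) are linearly independent.

Taking tensor products, we see that $G\in\JJ(\Delta,\tau)$ if and only if in $\psi(G)$
every monomial whose degrees $f_\nu$ in the $W_\nu$ satisfy $\sum f_\nu/t_\nu<\tau$ has
coefficient zero. These conditions are of the required size.

(iii) Choose a basis element from (i) uniformly at random. The $f_\nu/t_\nu$ are
independent, with values in $[0,1]$. For integers $0\leq f\leq t_\nu$,
\[
\operatorname{Prob}(f_\nu\geq f)=\prod_{i=1}^{N-1}\Big(\frac{t_\nu-f+i}{t_\nu+i}\Big)^{p_\nu}
\geq\Big(1-\frac f{t_\nu}\Big)^{n^2}.
\]
For $f=t_\nu/4n^2$ this is at least $3/4$. So $f_\nu/t_\nu$ has mean at least $2\theta$,
and Hoeffding's inequality applies.
\end{proof}

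Put
\[
\Delta^0_\nu:=\det\big(X_{\pi_\nu(k_\nu+i)}(\y_{\nu l})\big)_{1\leq i,l\leq p_\nu}.
\]
For a monomial, we write $j_\nu(x)$ for its total degree in the variables
$x(\y_{\nu1}),\ldots,x(\y_{\nu p_\nu})$, where $x$ is one of the chosen coordinates.
The \emph{length} of a polynomial is the sum of the absolute values of its coefficients.

\begin{prop}\label{aux}
There is a non-zero $P\in\JJ(\Delta^0,\theta m)$ with the following properties.

(i) Let $I\subset A$, $|I|=N$. In the coordinates $x_\alpha$ $(\alpha\in I)$, every
monomial of $P$ satisfies
\[
\Big|\sum_{\nu=1}^m\Big(\frac{j_\nu(x_\alpha)}{t_\nu}-\frac{p_\nu}N\Big)\Big|\leq\eps m
\quad\text{for }\alpha\in I.
\]

(ii) In the coordinates $X_1,\ldots,X_N$, every monomial of $P$ satisfies
\[
\sum_{\nu=1}^m\sum_{i=1}^Nj_\nu(X_{\pi_\nu(i)})\log\lambda_{\nu i}\leq\eps mZH+2n^2t_1.
\]

(iii) If in each block any $N$ of the $x_\alpha$ are taken as coordinates, then $P$ has
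integer coefficients and length at most $n^{8nt_1}$.
\end{prop}

\begin{proof}
For a uniformly random monomial of $\PP$, the blocks are independent, and
$j_\nu(x)/t_\nu$ lies in $[0,n]$ and has mean $p_\nu/N$. By Lemma \ref{gap}, the inner
sum in (ii) has absolute value at most $2n^2ZH$. By Lemma \ref{dav}, its mean is at most
$n^2t_\nu$. So by Hoeffding's inequality and Lemma \ref{det}, the requirements (i), (ii)
and $P\in\JJ(\Delta^0,\theta m)$ amount to at most
\[
\big(2n^2e^{-2\eps^2m/n^2}+e^{-\eps^2m/8n^4}+e^{-2\theta^2m}\big)\dim\PP
\leq\tfrac12\dim\PP
\]
linear equations in the coefficients of $P$ with respect to $X_1,\ldots,X_N$.

A change between our coordinate systems multiplies the length by at most $n^{2nt_1}$.
So the equations can be taken with integer coefficients of absolute value at most
$n^{2nt_1}$. By Siegel's Lemma they have a non-zero integer solution with entries of
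absolute value at most $n^{4nt_1}$. This gives (iii).
\end{proof}

\section{Proofs of Proposition \ref{roth} and Theorem \ref{th2}}\label{s7}

We need Evertse's sharp version of Roth's Lemma. The statement below follows from the case
of two variables per block of \cite[Lemma 26]{Ev}, which is restated as
\cite[Proposition 12.1]{EF}.

\begin{lemma}\label{rl}
Let $m\geq2$, $0<\eps'\leq1$, and let $t_1,\ldots,t_m$ be positive integers with
$t_\nu/t_{\nu+1}\geq2m^2/\eps'$. Let $F\in\Zz[U_1,\ldots,U_m]$ be non-zero, of length $L$
and of degree at most $t_\nu$ in $U_\nu$. Let $\xi_1,\ldots,\xi_m\in\OQq$ satisfy
\[
t_\nu h(\xi_\nu)\geq(3m^2/\eps')^m(t_1+\cdots+t_m+\log L)\quad(\nu=1,\ldots,m).
\]
Then the Taylor expansion of $F$ at $(\xi_1,\ldots,\xi_m)$ contains a term
$\prod_\nu(U_\nu-\xi_\nu)^{f_\nu}$ with $\sum_\nu f_\nu/t_\nu\leq2m\eps'$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{roth}]
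Let $P$ be as in Proposition \ref{aux}, and let $E\supseteq K$ be a number field over
which all $\g_{\nu j}$ are defined. Introduce new coordinates by
$\y_{\nu l}=\sum_jY_{\nu lj}\g_{\nu j}$, and put
\[
\Delta^1_\nu:=\det(Y_{\nu,l,k_\nu+i})_{1\leq i,l\leq p_\nu}.
\]
We first show that
\begin{equation}\label{7.1}
P\in\JJ(\Delta^1,\theta m/2).
\end{equation}
Let $\Phi$ be one of the linear forms which define this space by Lemma \ref{det}(ii), in
the coordinates $Y$. We estimate $\Phi(P)\in E$ at every place $w$.

Let $w\nmid v_0$, and express $P$ in the coordinates $x_\alpha$ $(\alpha\in I_w)$.
By Proposition \ref{aux}(i), $z_\nu=Z/t_\nu$ and $\sum_\alpha c_{\alpha w}=0$, every
monomial satisfies
\[
\sum_{\nu,\alpha}j_\nu(x_\alpha)z_\nu c_{\alpha w}\leq\eps mZ\sum_\alpha|c_{\alpha w}|.
\]
With Lemma \ref{dav}, Proposition \ref{aux}(iii) and \eqref{5.2}, we get
\begin{equation}\label{7.2}
\sum_{w\nmid v_0}\log\|\Phi(P)\|_w\leq2n^2\eps mZH+O(n^2t_1).
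\end{equation}

Let $w\mid v_0$. We use the Gauss norm in the variables $Y$ attached to
$\|\cdot\|_w^{1/d(w|v_0)}$. The linear form $X_{\pi_\nu(i)}(\y_{\nu l})$ has norm at most
$3^{N^2}\lambda_{\nu i}$. Put $B_\nu:=\prod_{i>k_\nu}3^{N^2}\lambda_{\nu i}$. By the
Cauchy--Binet formula,
\[
\Delta^0_\nu=b_\nu\Delta^1_\nu+G_\nu,
\]
where $b_\nu$ is a constant of norm at most $B_\nu$, and every term of $G_\nu$ involves
some $X_{\pi_\nu(i)}(\g_{\nu j})$ with $j\leq k_\nu<i$. By Lemmas \ref{dav} and
\ref{gap}(i), $G_\nu$ has norm at most $B_\nu e^{-\eta ZH/t_\nu}$.

By Lemma \ref{det}(i), $P$ is an integer combination of polynomials
$M\prod_\nu(\Delta^0_\nu)^{f_\nu}$ with $\sum f_\nu/t_\nu\geq\theta m$. These are
homogeneous for all the degrees $j_\nu(X_i)$, so those which occur satisfy the inequality
of Proposition \ref{aux}(ii). Expand the powers of $b_\nu\Delta^1_\nu+G_\nu$. A term of
the expansion either lies in $\JJ(\Delta^1,\theta m/2)$ and is annihilated by $\Phi$, or
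contains $\prod_\nu G_\nu^{f'_\nu}$ with $\sum f'_\nu/t_\nu\geq\theta m/2$. Hence
\begin{equation}\label{7.3}
\sum_{w\mid v_0}\log\|\Phi(P)\|_w\leq\big(\eps-\tfrac12\eta\theta\big)mZH+O(n^3t_1).
\end{equation}
We have $3n^2\eps-\frac12\eta\theta<-1/(250n^5)$ and $ZH\geq\Omega t_1$. So the sum of
the bounds in \eqref{7.2} and \eqref{7.3} is negative, and the product formula gives
$\Phi(P)=0$. This proves \eqref{7.1}.

We now degenerate the determinants to linear forms. Consider one block, and drop the
index $\nu$. Let $I$ and $\xi=\xi_{\beta\alpha}$ be as in Lemma \ref{gap}(ii). Take as
coordinates those indexed by $I\cup\{\beta_1,\ldots,\beta_p\}$, where $\beta_1=\beta$.
The forms $\ell_i:=x_{\beta_i}-\sum_{\gamma\in I}\xi_{\beta_i\gamma}x_\gamma$
($i=1,\ldots,p$) define $T$ in $V$. So $\Delta^1$ is a non-zero constant multiple of
$\det(\ell_i(\y_l))$.

Give weight $0$ to the variables $x_\alpha(\y_1)$ and $x_{\beta_l}(\y_l)$
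($l=1,\ldots,p$). Give all other variables, in all blocks, positive weights which are
linearly independent over $\Qq$. Write $\operatorname{in}G$ for the part of lowest weight
of a polynomial $G$. Up to a constant factor,
\[
\operatorname{in}\Delta^1=\big(x_\beta(\y_1)-\xi x_\alpha(\y_1)\big)
\prod_{l=2}^px_{\beta_l}(\y_l).
\]
The initial parts of the elements of a subspace span a space of the same dimension.
So each $\PP_\nu$ has a basis which is adapted to the filtration by powers of
$\Delta^1_\nu$ and has linearly independent initial parts. The products of these basis
elements again have linearly independent initial parts. Hence \eqref{7.1} implies
$\operatorname{in}P\in\JJ(\operatorname{in}\Delta^1,\theta m/2)$.

By the choice of the weights and by homogeneity, a monomial of $\operatorname{in}P$ is
determined by its degrees in the $m$ variables $U_\nu:=x_\beta(\y_{\nu1})$, where $\beta$
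depends on $\nu$. Set all other variables equal to $1$. We obtain a non-zero
$F\in\Zz[U_1,\ldots,U_m]$, of degree at most $t_\nu$ in $U_\nu$ and length at most
$n^{8nt_1}$. All terms of its Taylor expansion at $(\xi_1,\ldots,\xi_m)$ have
$\sum f_\nu/t_\nu\geq\theta m/2$. On the other hand,
\[
t_\nu/t_{\nu+1}\geq\Omega,\qquad t_\nu h(\xi_\nu)\geq ZH/2n\geq\Omega t_1/2n.
\]
As $\Omega=e^{m^2}$, Lemma \ref{rl} applies with $\eps'=\theta/5$ and gives a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We may assume that $z_0=0$. It suffices to treat positive solutions, since we may invert
the $\alpha_i$. Call a set of positive integers $z_1<z_2<\cdots$ \emph{sparse} if
$z_{j+1}\geq\Omega^2z_j$ for all $j$. Since $\log\Omega^2=2m^2$, it is enough to prove the
following: if $A$ is non-degenerate, $|A|\leq n$, $Y$ is sparse and $e(A,Y)>0$, then
\[
|Y|\leq|A|(16n^2+n+m).
\]

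We use induction on $|A|$. For $|A|=1$ the set $Y$ is empty. Let $|A|\geq2$, assume that
$1\in A$, and put $H:=\diam A$. The graph on $A$ which joins elements at distance less
than $H/n$ is disconnected. So there is a partition $A=A'\cup A''$ as in
Proposition \ref{roth}.

Put $\EE_j:=\EE(A,\{z_1,\ldots,z_j\})$, and let $j>16n^2$. By Proposition \ref{small},
$z_{j-1}H\geq n^{-c_1}$. By Lemma \ref{cramer}, $\EE_{j-1}$ has a basis of vectors $\av$
with $h(\av)\leq\Lambda(z_{j-1}H)$. As $Y$ is sparse, they satisfy
$z_jH\geq\Omega(1+h(\av))$.

There are at most $n$ indices $j$ with $\EE_j\neq\EE_{j-1}$. By Proposition \ref{roth},
for all but at most $m$ of the other indices $j>16n^2$, the sum
$\sum_{\alpha\in A'}a_\alpha\alpha^{z_j}$ vanishes on this basis, and hence on
$\EE(A,Y)$. Fix a non-zero $\av\in\EE(A,Y)$. Its two subsums, over $A'$ and over $A''$,
vanish at all but at most $16n^2+n+m$ elements of $Y$. One of them has a non-zero
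coefficient, and the induction hypothesis applies to it.
\end{proof}

\section{Two gap principles}\label{s8}

Let $A$ be non-degenerate of rank at most $r$, with $1\in A$ and $2\leq|A|\leq n$. Let
$S_j,\prec_j,\varphi_j$ be as in Lemma \ref{order}. Put
\[
A(H):=\{\alpha\in A:h(\alpha)\leq H\},\qquad\gamma:=n^{-3r},\qquad\rho:=n^{3r+c_3},
\]
where $c_3$ is so large that
\begin{equation}\label{8.1}
\gamma\rho\kappa/2>2\Lambda(\kappa)\quad\text{for all }\kappa\geq n^{-c_1}.
\end{equation}
We call $Y',Y''\subset\Zz$ a \emph{separated pair} if both sets have at least $16n^2$
elements, and both have diameter at most $\rho^{-2}$ times their distance. For such a
pair we fix $z'\in Y'$, $z''\in Y''$, and put $D:=z''-z'$. If $e(A(H),Y')>0$, then
Proposition \ref{small} shows that
\begin{equation}\label{8.2}
\kappa:=2|D|H/\rho^2\geq n^{-c_1},\qquad\text{and so}\qquad
\gamma|D|H/\rho>2\Lambda(\kappa).
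\end{equation}

\begin{lemma}\label{blocks}
Put $C:=60\rho^2n^{c'}$. If $Y$ is finite, $e(A,Y)>0$ and $|Y|\geq16n^2C$, then $Y$
contains a separated pair of sets, each with at least $|Y|/C$ elements.
\end{lemma}

\begin{proof}
Let $J$ be a shortest interval containing at least $|Y|/20$ elements of $Y$. Let $\ell>0$
be its length, and take $z_0\in J\cap Y$. The interval $[z_0-3\ell,z_0+3\ell]$ is a union
of seven intervals shorter than $J$. So more than half of $Y$ lies outside it.

By Theorem \ref{th2}, there is an interval $J'=\{z:2^k\leq\pm(z-z_0)<2^{k+1}\}$ with
$2^{k+1}>3\ell$ which contains at least $|Y|/4n^{c'}$ elements of $Y$. The distance
between $J$ and $J'$ is at least $2^k/3$, and both have length at most $2^k$. Cut each of
them into $3\rho^2$ equal parts, and take a part with the most elements of $Y$.
\end{proof}

The first gap principle shortens equations.

\begin{prop}\label{gap1}
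Let $Y',Y''$ be a separated pair with $D>0$, and let $B\subseteq A(H)$. Let $P,Q$ be
non-empty subsets of $B$ with $\min_P\varphi_j-\max_Q\varphi_j\geq\gamma H/\rho$ for
some $j$. Then
\[
e(B\setminus P,Y')+e(B\setminus Q,Y'')\geq e(B,Y'\cup Y'').
\]
\end{prop}

\begin{proof}
Choose a basis of the linear forms on $\EE(B,Y')$ consisting of coordinates, with as many
as possible indexed by $P$. The others are indexed by a set $B'$ with
$|B'|=e(B\setminus P,Y')$. Define $B''$ in the same way from $Q$ and $Y''$.

If the assertion fails, there is a non-zero $\av\in\EE(B,Y'\cup Y'')$ vanishing on
$B'\cup B''$. In particular, \eqref{8.2} holds. Put $p_\alpha:=a_\alpha\alpha^{z'}$ and
$q_\alpha:=a_\alpha\alpha^{z''}=\alpha^Dp_\alpha$. Apply Lemma \ref{cramer}(ii) to the
matrices $(\alpha^{z-z'})_{z\in Y'}$ and $(\alpha^{z-z''})_{z\in Y''}$. It gives
\[
\max_B\|p_\alpha\|_v\leq C'_v\max_P\|p_\alpha\|_v,\qquad
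\max_B\|q_\alpha\|_v\leq C''_v\max_Q\|q_\alpha\|_v,
\]
where $C'_v,C''_v\geq1$ and $\sum_v\log(C'_vC''_v)\leq2\Lambda(\kappa)$. Hence
\[
\big(\min_P\|\alpha\|_v\big/\max_Q\|\alpha\|_v\big)^D\leq C'_vC''_v.
\]
For all $v\in S_j$, the minimum and the maximum are attained at the same two elements
of $A$. Taking the product over $v\in S_j$, we get $\gamma DH/\rho\leq2\Lambda(\kappa)$,
against \eqref{8.2}.
\end{proof}

The second gap principle concerns the terms of one scale, modulo the terms of much smaller
height. Let $H>0$, $B:=A(H/\rho^2)$ and $O\subseteq A(H)\setminus B$. Denote by $u(O,Y)$
the dimension of the projection of $\EE(B\cup O,Y)$ to $K^O$. For a separated pair, let
$\KK$ be the space of ${\bf q}\in K^O$ for which there is ${\bf b}\in\EE(B,Y')$ with
\begin{equation}\label{8.3}
\sum_{\alpha\in O}q_\alpha\alpha^z=\sum_{\alpha\in B}b_\alpha\alpha^z
\quad\text{for }z\in Y''.
\end{equation}

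\begin{prop}\label{gap2}
Let $P\subseteq O$, and suppose that for some $j$ we have
$\operatorname{sign}(D)\varphi_j(\alpha)\geq\gamma H/\rho$ for all $\alpha\in P$. Then
\[
u(O\setminus P,Y')+\dim\KK\geq u(O,Y'\cup Y'').
\]
\end{prop}

\begin{proof}
Let $\XX$ be the space of $({\bf b},{\bf p},{\bf q})\in K^B\times K^O\times K^O$ with
\begin{align*}
\sum_Bb_\alpha\alpha^{z-z'}+\sum_Op_\alpha\alpha^{z-z'}&=0\quad(z\in Y'),\\
\sum_Bb_\alpha\alpha^{z-z'}+\sum_Oq_\alpha\alpha^{z-z''}&=0\quad(z\in Y'').
\end{align*}
The exponents have absolute value at most $2|D|$ for $\alpha\in B$, and at most
$|D|/\rho^2$ for $\alpha\in O$. So Lemma \ref{cramer} applies with $\kappa$ as in
\eqref{8.2}.

Choose a basis of the linear forms on $\XX$ from the coordinates, greedily and in the
following order. First take $p_\alpha$ with $\alpha$ in a set $P_0\subseteq P$, then
$p_\alpha$ with $\alpha$ in a set $P_1\subseteq O\setminus P$, then $q_\alpha$ with
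$\alpha$ in a set $Q_1\subseteq O$, and last some of the $b_\alpha$. Then $|P_1|$ is the
dimension of the space of those ${\bf p}$ which occur in $\XX$ and vanish on $P$. Hence
$|P_1|\leq u(O\setminus P,Y')$. Likewise, $|Q_1|$ is the dimension of the space of those
${\bf q}$ which occur with ${\bf p}={\bf 0}$. Hence $|Q_1|=\dim\KK$.

If the assertion fails, there is $\av\in\EE(B\cup O,Y'\cup Y'')$ which vanishes on
$P_1\cup Q_1$ but not on $O$. In particular, \eqref{8.2} holds. From $\av$ we get a point
of $\XX$ with $p_\alpha=a_\alpha\alpha^{z'}$ and $q_\alpha=\alpha^Dp_\alpha$. On $\XX$,
the vectors ${\bf p},{\bf q}$ depend only on the first three groups of basis coordinates.
So without changing ${\bf p},{\bf q}$ we may make the fourth group zero. Now all basis
coordinates vanish except the $p_\alpha$ with $\alpha\in P_0$, and these are not all zero.
Lemma \ref{cramer}(ii) gives
\[
\max_{P_0}\|\alpha^Dp_\alpha\|_v\leq C_v\max_{P_0}\|p_\alpha\|_v,
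\]
whence $\min_{P_0}\|\alpha^D\|_v\leq C_v$. For all $v\in S_j$ this minimum is attained
at the same $\alpha$. Taking the product over $v\in S_j$, we get
$\gamma|D|H/\rho\leq\Lambda(\kappa)$, against \eqref{8.2}.
\end{proof}

\section{Proof of Proposition \ref{main}}\label{s9}

Put $n_0:=|A|$ and $e:=e(A,Y)$. Clearly $n_0\geq2$. Let $H_0>0$ be the least radius of a
closed ball, centred at an element of $A$, which contains more than $n_0/2$ elements
of $A$. After multiplying $A$ by a constant, we may assume that the centre is $1$. Thus
\begin{equation}\label{9.1}
|A\setminus A(H_0)|<n_0/2,\qquad
\diam B\geq H_0\ \text{ for all } B\subseteq A\text{ with }|B|>n_0/2.
\end{equation}

We shall apply Lemma \ref{blocks} at most $2r$ times in succession. Since $C=n^{O(r)}$,
we can choose $c_4$ such that $n^{c_4r^2}\geq16n^2C^{2r}$. Then all these applications are
allowed, and all the sets obtained have at least $n^{-c_4r^2}|Y|$ elements. It suffices to
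find $A_1$, and such a set $Y_1$ or $Y_1=Y$, with one of the following properties:
\begin{itemize}
\item[(a)] $|A_1|\leq(1-\frac1{8r})n_0$ and $e(A_1,Y_1)\geq e/4$;
\item[(b)] $|A_1|\leq n_0/2$ and $e(A_1,Y_1)\geq e/16r$;
\item[(c)] $A_1=A$ and $e(A,Y_1)\geq17e/16$.
\end{itemize}
Indeed, $(1-\frac1{8r})^{-16r}>7$ and $2^{16r}>32r$.

\medskip\noindent
{\bf Case 1: $e(A(\rho H_0),Y)\geq e/2$.}
Put $B:=A(\rho H_0)$. If $|B|\leq3n_0/4$, then (a) holds with $A_1=B$ and $Y_1=Y$.

Otherwise, put $t:=\lceil n_0/8r\rceil$. For each $j$, remove from $B$ its first $t-1$ and
last $t-1$ elements with respect to $\prec_j$. More than $n_0/2$ elements remain.
By \eqref{9.1} and Lemma \ref{order}, on two of them the values of some $\varphi_j$ differ
by at least $\gamma H_0$. Let $P$ consist of the last $t$ elements of $B$ for $\prec_j$,
and $Q$ of the first $t$. Then $\min_P\varphi_j-\max_Q\varphi_j\geq\gamma H_0$.

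Take a separated pair in $Y$ from Lemma \ref{blocks}, labelled so that $D>0$.
Proposition \ref{gap1} with $H=\rho H_0$ shows that (a) holds for $(B\setminus P,Y')$ or
for $(B\setminus Q,Y'')$.

\medskip\noindent
{\bf Case 2: $e(A(\rho H_0),Y)<e/2$.}
For $s\geq0$ put
\[
R_s:=A(\rho^{s+1}H_0)\setminus A(\rho^sH_0).
\]
For $W\subseteq Y$, let $u_s(W)$ be the dimension of the projection of
$\EE(A(\rho^{s+1}H_0),W)$ to $K^{R_s}$. Then
\begin{equation}\label{9.2}
e(A,W)=e(A(H_0),W)+\sum_{s\geq0}u_s(W),
\end{equation}
and no term on the right decreases when $W$ is replaced by a subset. By assumption,
$\sum_{s\geq1}u_s(Y)>e/2$. So there is a finite set $\Sigma$ of positive integers, all of
the same parity, with
\begin{equation}\label{9.3}
\sum_{s\in\Sigma}u_s(Y)\geq e/4.
\end{equation}
The sets $O_s^0:=R_{s-1}\cup R_s$ $(s\in\Sigma)$ are pairwise disjoint subsets of
$A\setminus A(H_0)$.

Number the $2r$ functions $\pm\varphi_j$ as $\psi_1,\ldots,\psi_{2r}$. Starting from
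$Y^0:=Y$, we define $Y^i$ and $O_s^i$ for $i=1,\ldots,2r$. Take a separated pair $Y',Y''$
in $Y^{i-1}$ from Lemma \ref{blocks}. Label it so that $D$ has the sign occurring in
$\psi_i=\pm\varphi_j$, and put $Y^i:=Y'$. We may assume that
\begin{equation}\label{9.4}
e(A\setminus A(H_0),Y'')<e/16r,
\end{equation}
since otherwise (b) holds. For $s\in\Sigma$, put
\[
P_s^i:=\{\alpha\in O_s^{i-1}\cap R_s:\ \psi_i(\alpha)\geq\gamma h(\alpha)\},\qquad
O_s^i:=O_s^{i-1}\setminus P_s^i.
\]
We apply Proposition \ref{gap2} with $H=\rho^{s+1}H_0$, $O=O_s^{i-1}$ and $P=P_s^i$.
Writing $\KK_s^i$ for the space $\KK$, we obtain
\begin{equation}\label{9.5}
u(O_s^i,Y^i)\geq u(O_s^{i-1},Y^{i-1})-\dim\KK_s^i.
\end{equation}
Put $k:=\sum_{i=1}^{2r}\sum_{s\in\Sigma}\dim\KK_s^i$. We estimate $e(A,Y^{2r})$ in two
ways, one useful for small $k$ and the other for large $k$.

By Lemma \ref{order}(ii), every element of $R_s$ is removed at some step, so
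$O_s^{2r}=R_{s-1}$. Moreover, $u(O_s^0,Y)=u_{s-1}(Y)+u_s(Y)$. Summing \eqref{9.5} over $i$
therefore gives
\[
u_{s-1}(Y^{2r})\geq u_{s-1}(Y)+u_s(Y)-\sum_i\dim\KK_s^i\qquad(s\in\Sigma).
\]
With \eqref{9.2} and \eqref{9.3}, this yields
\begin{equation}\label{9.6}
e(A,Y^{2r})\geq e+e/4-k.
\end{equation}

Next, consider step $i$ and the evaluation map $K^A\to K^{Y''}$. The image of
$\EE(A,Y')$ has dimension
\[
e(A,Y')-e(A,Y'\cup Y'')\leq e(A,Y^i)-e(A,Y^{i-1}).
\]
By \eqref{8.3}, it contains the image of $\sum_{s\in\Sigma}\KK_s^i$. This sum is direct,
since the sets $O_s^0$ are disjoint. By \eqref{9.4}, the kernel of the evaluation map on
it has dimension less than $e/16r$. Hence
\[
e(A,Y^i)-e(A,Y^{i-1})\geq\sum_{s\in\Sigma}\dim\KK_s^i-e/16r.
\]
Summing over $i$, we get
\begin{equation}\label{9.7}
e(A,Y^{2r})\geq e+k-e/8.
\end{equation}
The average of \eqref{9.6} and \eqref{9.7} is $e(A,Y^{2r})\geq17e/16$. So (c) holds with
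$Y_1=Y^{2r}$. This proves Proposition \ref{main}, and with it Theorem \ref{th1}. \qed

\begin{thebibliography}{99}

\bibitem{AV1} F. Amoroso, E. Viada, \emph{Small points on subvarieties of a torus},
Duke Math. J. 150 (2009), 407--442.

\bibitem{AV2} F. Amoroso, E. Viada, \emph{On the zeros of linear recurrence sequences},
Acta Arith. 147 (2011), 387--396.

\bibitem{BB} E. Bavencoffe, J.-P. B\'ezivin, \emph{Une famille remarquable de suites
r\'ecurrentes lin\'eaires}, Monatsh. Math. 120 (1995), 189--203.

\bibitem{Bilu} Yu. Bilu, \emph{Limit distribution of small points on algebraic tori},
Duke Math. J. 89 (1997), 465--476.

\bibitem{CZ} P. Corvaja, U. Zannier, \emph{On integral points on surfaces},
Ann. of Math. 160 (2004), 705--726.

\bibitem{Dob} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible
factors of a polynomial}, Acta Arith. 34 (1979), 391--401.

\bibitem{Ev} J.-H. Evertse, \emph{An improvement of the quantitative Subspace theorem},
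Compositio Math. 101 (1996), 225--311.

\bibitem{EF} J.-H. Evertse, R. G. Ferretti, \emph{A further improvement of the Quantitative
Subspace Theorem}, Ann. of Math. 177 (2013), 513--590.

\bibitem{ES} J.-H. Evertse, H. P. Schlickewei, \emph{A quantitative version of the Absolute
Subspace Theorem}, J. reine angew. Math. 548 (2002), 21--127.

\bibitem{ESS} J.-H. Evertse, H. P. Schlickewei, W. M. Schmidt, \emph{Linear equations in
variables which lie in a multiplicative group}, Ann. of Math. 155 (2002), 807--836.

\bibitem{FW} G. Faltings, G. W\"ustholz, \emph{Diophantine approximations on projective
spaces}, Invent. Math. 116 (1994), 109--138.

\bibitem{Hoe} W. Hoeffding, \emph{Probability inequalities for sums of bounded random
variables}, J. Amer. Statist. Assoc. 58 (1963), 13--30.

\bibitem{Len} H. W. Lenstra, Jr., \emph{On the factorization of lacunary polynomials},
in: Number Theory in Progress, Vol. 1, de Gruyter, 1999, 277--291.

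\bibitem{Mig} M. Mignotte, \emph{Sur un th\'eor\`eme de M. Langevin},
Acta Arith. 54 (1989), 81--86.

\bibitem{vdPS} A. J. van der Poorten, H. P. Schlickewei, \emph{Zeros of recurrence
sequences}, Bull. Austral. Math. Soc. 44 (1991), 215--223.

\bibitem{Rem} G. R\'emond, \emph{Sur les sous-vari\'et\'es des tores},
Compositio Math. 134 (2002), 337--366.

\bibitem{RT} D. Roy, J. L. Thunder, \emph{An absolute Siegel's Lemma},
J. reine angew. Math. 476 (1996), 1--26.

\bibitem{RV} M. Ru, P. Vojta, \emph{A birational Nevanlinna constant and its consequences},
Amer. J. Math. 142 (2020), 957--991.

\bibitem{Schl} H. P. Schlickewei, \emph{Multiplicities of recurrence sequences},
Acta Math. 176 (1996), 171--243.

\bibitem{SSW} H. P. Schlickewei, W. M. Schmidt, M. Waldschmidt, \emph{Zeros of linear
recurrence sequences}, Manuscripta Math. 98 (1999), 225--241.

\bibitem{Schm72} W. M. Schmidt, \emph{Norm form equations},
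Ann. of Math. 96 (1972), 526--551.

\bibitem{Schm99} W. M. Schmidt, \emph{The zero multiplicity of linear recurrence
sequences}, Acta Math. 182 (1999), 243--282.

\bibitem{St} R. Stephan, \emph{The Evertse--Ferretti interval result for a set of weights,
and the exponent $1/2$ in three complexity bounds}, arXiv:2611.16536.

\end{thebibliography}

\end{document}
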